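\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\haus}{\mathscr H}
\newcommand{\dist}{\mathsf d}
\newcommand{\md}{\mathsf m_\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm d}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\V}{\mathbf V_k}
\newcommand{\IV}{\mathbf{IV}_k}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Varifolds under lower curvature bounds]{Allard's theorems and soap bubbles on spaces with lower sectional curvature bounds}
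\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a theory of varifolds with bounded mean curvature, of any dimension and codimension, in finite dimensional Alexandrov spaces. It includes classical varifolds in Riemannian manifolds, quasigeodesics, and solutions of the Plateau problem.

We prove that integral varifolds are compact under non-collapsed Gromov--Hausdorff convergence, with no restriction on the singularities of the limit. We also prove a Michael--Simon inequality, a monotonicity formula, and an $\eps$-regularity theorem. No constant depends on an upper curvature bound or on the injectivity radius.

As an application we obtain a soap bubble theorem at infinity for manifolds with non-negative sectional curvature and Euclidean volume growth. It requires no stability, no area bound, and no regularity of the asymptotic cone.
\end{abstract}

\maketitle

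\section{Introduction}

\subsection*{Mean curvature and lower curvature bounds}

Perimeter minimizers and isoperimetric sets can be studied in spaces that have only a lower curvature bound. Mondino and Semola \cite{MS} and Antonelli, Pasqualetto, Pozzetta and Semola \cite{APPS} encode the mean curvature of such a set in a Laplacian comparison for the distance from it. This replaces the variation formulas, which are not available, and in \cite{APPS} it leads to the sharp concavity of the isoperimetric profile.

These works concern minimizers of codimension one. The classical theory of Allard \cite{Allard} covers all critical points of the area, in every codimension. Its starting point is the monotonicity formula, whose usual proof needs an \emph{upper} curvature bound and a lower bound on the injectivity radius. Bi-Lipschitz charts are no substitute, since they do not control the first variation.

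Here we show that a lower bound on the sectional curvature and on the volume suffices. Throughout, $n\ge2$, $1\le k<n$, $0\le\kappa\le1$, and $(X,\dist)$ is a complete $n$-dimensional Alexandrov space with curvature $\ge-\kappa$, possibly with boundary. Set
\[
\md(r):=\frac{\cosh(\sqrt\kappa\,r)-1}{\kappa},\qquad \mathsf m_0(r):=\frac{r^2}2,\qquad \dist_q:=\dist(q,\cdot),\qquad f_q:=\md\circ\dist_q .
\]
A Radon measure is \emph{$k$-rectifiable} if it has the form $\mu=\theta\haus^k\res\Sigma$ with $\Sigma$ countably $k$-rectifiable. Lipschitz functions then have a tangential gradient $\nabla^\mu$, see Section \ref{ss:rect}.

\begin{definition}\label{def:main}
Let $U\subset X$ be open and $\Lambda\ge0$. We denote by $\V(U;\kappa,\Lambda)$ the class of $k$-rectifiable measures $\mu$ on $U$ such that
\begin{equation}\label{eq:def}
-\int\langle\nabla^\mu f_q,\nabla^\mu\varphi\rangle\di\mu\le\int\big(k\,\md''(\dist_q)+\Lambda\,\md'(\dist_q)\big)\varphi\di\mu
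\end{equation}
for every $q\in X$ and every Lipschitz $\varphi\ge0$ with compact support in $U$. The subclass with integer multiplicity $\theta$ is $\IV(U;\kappa,\Lambda)$.
\end{definition}

For a curve and $\Lambda=0$, this is the inequality that defines the quasigeodesics of Perelman and Petrunin \cite{PP,Pet}. Rectifiable varifolds with $|H|\le\Lambda$ in a Riemannian manifold satisfy \eqref{eq:def}. So do area minimizing integral currents in any Alexandrov space, with $\Lambda=0$. Both facts are proved in Proposition \ref{prop:examples}.

\subsection*{Main results}

The first result is the integral compactness theorem.

\begin{theorem}\label{thm:compact}
Let $(X_i,p_i)\to(X,p)$ be a pointed Gromov--Hausdorff converging sequence of $n$-dimensional Alexandrov spaces with curvature $\ge-\kappa$ and $\haus^n(B_1(p_i))\ge v>0$. Let $\mu_i\in\IV(B_R(p_i);\kappa,\Lambda)$ satisfy $\sup_i\mu_i(B_r(p_i))<\infty$ for all $r<R$. Then a subsequence converges weakly to some $\mu\in\IV(B_R(p);\kappa,\Lambda)$, and the supports converge locally in the Hausdorff sense.
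\end{theorem}

In particular, limits of minimal submanifolds are rectifiable and have integer multiplicity, even where they lie inside the singular set of $X$.

Inequality \eqref{eq:def} has the opposite direction to the one used in the proof of the monotonicity formula. Nevertheless, the following holds.

\begin{theorem}\label{thm:mono}
\leavevmode
\begin{enumerate}
\item If $X$ is a cone with vertex $p$ and $\mu\in\V(B_R(p);0,0)$, then $r^{-k}\mu(B_r(p))$ is non-decreasing on $(0,R)$.
\item Let $\haus^n(B_1(p))\ge v$, $R\le1$ and $\mu\in\V(B_R(p);\kappa,\Lambda)$. For every $\eps>0$ and $r\le R$,
\[
\mu(B_r(p))\le C(n,v,\Lambda,\eps)\,(r/R)^{k-\eps}\mu(B_R(p)).
\]
\item If in addition $\mu$ has integer multiplicity and $p\in\spt\mu$, then $\mu(B_r(p))\ge c(n,v,\Lambda)r^k$ for $r\le R$.
\end{enumerate}
\end{theorem}

Next comes the regularity theorem. We write $\omega_k$ for the volume of the unit ball of $\R^k$.

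\begin{theorem}\label{thm:reg}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Assume that $\kappa\le\delta^3$ and $\haus^n(B_{1/\delta}(p))\ge(1-\delta)\omega_n\delta^{-n}$, and let
\[
\mu\in\IV(B_1(p);\kappa,\delta),\qquad p\in\spt\mu,\qquad \mu(B_1(p))\le(1+\delta)\omega_k .
\]
Then for all $x\in\spt\mu\cap B_{1/2}(p)$ and $r\le1/8$ we have $|\mu(B_r(x))-\omega_kr^k|\le\eps r^k$, and $\spt\mu\cap B_r(x)$ is within Gromov--Hausdorff distance $\eps r$ of the ball of radius $r$ in $\R^k$.
\end{theorem}

For small $\eps$, the metric Reifenberg theorem \cite[Appendix 1]{CC} then shows that $\spt\mu\cap B_{1/2}(p)$ is a $k$-manifold with bi-H\"older charts.

Finally, we return to the critical points of the isoperimetric problem. Let $\vartheta(y):=\lim_{r\to0}\haus^n(B_r(y))/(\omega_nr^n)$ be the volume density. We call a ball $B_1(y)$ \emph{conical} if $\haus^n(B_r(y))=\vartheta(y)\omega_nr^n$ for all $r\le1$.

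\begin{theorem}\label{thm:soap}
Let $(M_i,p_i)$ be complete Riemannian $n$-manifolds with sectional curvature $\ge-\kappa_i$, where $\kappa_i\to0$, converging to an $n$-dimensional cone $X$ with vertex $p$. Let $E_i\subset B_R(p_i)$ be non-empty smooth open sets, with $R<\infty$, whose boundaries have mean curvature converging uniformly to $n-1$.

Then, along a subsequence, $E_i$ converges in $L^1$ to a finite, non-empty union of disjoint conical balls $B_1(y_1),\dots,B_1(y_N)$. Moreover $\partial E_i$ converges in the Hausdorff sense to the union of the corresponding spheres, and
\[
\haus^{n-1}(\partial E_i)\to n\omega_n\sum_{j=1}^N\vartheta(y_j).
\]
\end{theorem}

\subsection*{Consequences and strategies of the proofs}

Let $M$ have non-negative sectional curvature and Euclidean volume growth, and fix $p\in M$. Theorem \ref{thm:soap} applies, after rescaling, to domains in $B_{Rr}(p)$ whose boundary has constant mean curvature $(n-1)/r$, as $r\to\infty$. Suppose that all conical balls of the asymptotic cone are centred at the vertex, as happens when the cone is smooth with positive scalar curvature elsewhere. Then these domains are asymptotic to $B_r(p)$, and their isoperimetric ratio tends to the sharp constant of \cite{Brendle}.

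For the Plateau problem, Theorem \ref{thm:mono} gives interior density bounds in every Alexandrov space. By Theorem \ref{thm:reg}, a solution is a manifold near each interior point of density one at which $X$ is regular.

The proofs use two facts. First, by a volume count, finitely many distance functions detect every tangent direction. Second, if functions with controlled Laplacian along $\mu_i$ tend to zero on the support of the limit measure, then their tangential gradients tend to zero. Together, these facts show that varifolds which concentrate on a Euclidean factor of the limit space become tangent to it, and that their limit is stationary there (Proposition \ref{prop:split}). Any measure is in this situation after blowing up at a typical point, which allows us to work on the singular set.

For Theorem \ref{thm:mono} we prove that \eqref{eq:def} is an equality when $q$ is the vertex of a cone. By the cosine law, the defect in \eqref{eq:def} for the vertex is bounded by the defect for any other point $x$. The latter is negligible near $x$ when $x$ is typical. The same argument gives a Minkowski formula, from which Theorem \ref{thm:soap} follows.

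Neither geometric hypothesis can be dropped. Helices on collapsing flat cylinders converge to a line with arbitrary real multiplicity $\ge1$. A Ricci bound is also insufficient: rescale the Eguchi--Hanson metric by $i^{-2}$ and take its minimal sphere with multiplicity $i^2$. The limit is a Dirac mass, so the analogues of Theorem \ref{thm:compact} and Theorem \ref{thm:mono}(2) fail.

We do not remove the loss $\eps$ in Theorem \ref{thm:mono}(2), and we do not prove Theorem \ref{thm:soap} under a Ricci bound alone. The problems on $\mathrm{RCD}(K,\infty)$ and $\mathrm{CD}(K,N)$ spaces posed in \cite{APPS} are not addressed here.

\subsection*{Comparison with the previous literature}

\begin{itemize}
\item For single curves, the counterpart of Theorem \ref{thm:compact} is the stability of quasigeodesics \cite{PP,Pet}. Allard's regularity theorem under two-sided Alexandrov curvature bounds is proved in \cite{ACSN}.
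\item For perimeter minimizers under lower Ricci bounds, $\eps$-regularity is due to \cite{MS} and Ding \cite{Ding}, and monotonicity in cones to \cite{FMS}. We deduce Theorem \ref{thm:reg} from compactness by the iteration used in \cite{MS}.
\item Brendle \cite{Brendle} proved a Michael--Simon inequality for smooth submanifolds under non-negative sectional curvature. Our proof for varifolds uses projections and Serre's inequality \cite{Serre}. For this approach in Euclidean space see \cite{DP,DGPR}.
\item The volume count in Lemma \ref{lem:net} comes from Perelman's construction of concave functions, see \cite{Pet}. Nepechiy \cite{Nep} constructed almost optimally convex approximations of the squared distance. These are closely related to Proposition \ref{prop:cone}, although we do not use them.
\item The truncation in Lemma \ref{lem:local} is that of Boccardo and Murat \cite{BM}. The integrality argument adapts Allard's strong constancy lemma \cite{Allard2,DDG}.
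\item Combining the Minkowski formula with the Heintze--Karcher inequality is the method of Montiel and Ros \cite{MR}. Bubbling in $\R^n$ is described in \cite{CM,DM}.
\end{itemize}

\section{Preliminaries}

\subsection{Alexandrov spaces and their convergence}

We refer to \cite{BGP,Pet} for the following facts. Convergence of spaces is realized in a common proper metric space. Weak convergence of measures on an open set is tested against continuous functions with compact support in it. In the absence of collapse, the measures $\haus^n$ converge. By the Bishop--Gromov inequality, $\vartheta$ is therefore lower semicontinuous along such sequences.

A \emph{cone} is a Euclidean cone of curvature $\ge0$. For vectors in a cone we set $\langle v,w\rangle:=|v||w|\cos\angle(v,w)$. A cone splits as $\R^j\times C$, where $C$ contains no line, and we call $\R^j\times\{o\}$ its \emph{spine}. The spine consists of the vectors that have an opposite, and each function $\langle\zeta,\cdot\rangle$ is linear on it. We denote the spine of $T_xX$ by $L_x$. If $\kappa=0$ and $r^{-n}\haus^n(B_r(y))$ is constant, then $X$ is a cone with vertex $y$, see \cite{DG}.

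Let $\xi$ be the direction at $x$ of any minimizing geodesic to $q$, and let $\gamma$ be a unit speed minimizing geodesic from $x$. Hinge comparison gives
\begin{equation}\label{eq:hinge}
\dist_q(\gamma(t))\le\dist_q(x)-t\langle\xi,\gamma'(0)\rangle+\Big(\sqrt\kappa+\frac1{\dist_q(x)}\Big)t^2\qquad\text{for }0\le t\le\frac{\dist_q(x)}2.
\end{equation}
The differential of $\dist_q$ at $x$ is $v\mapsto-\max_\xi\langle\xi,v\rangle$.

Hinge comparison also shows that $X$ is directionally limited in the sense of \cite[2.8.9]{Federer}. Hence the Lebesgue--Besicovitch differentiation theorem holds for all Radon measures on $X$. For any such measure $\nu$,
\begin{equation}\label{eq:doubling}
\liminf_{\rho\to0}\frac{\nu(B_{2\rho}(x))}{\nu(B_\rho(x))}<\infty\qquad\text{for $\nu$-a.e. }x.
\end{equation}
Indeed, where this fails we have $\nu(B_\rho(x))=o(\rho^n)$, and such points form a $\nu$-null set.

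\subsection{Rectifiable measures}\label{ss:rect}

\begin{lemma}\label{lem:spine}
Let $\mu$ be a Radon measure on an open subset of $X$. For $\mu$-a.e. $x$ and all $\rho_l\to0$, every weak limit of $\mu/\mu(B_{2\rho_l}(x))$ on $B_2(o)\subset T_xX$, along $(X,\dist/\rho_l,x)\to T_xX$, is concentrated on $L_x$.
\end{lemma}

\begin{proof}
Let $K$ be a compact set on which $\vartheta$ is continuous, and let $x\in K$. If $y\in T_xX$ is a limit of points of $K$ under the rescalings, then $\vartheta(y)\le\vartheta(x)$. Since $\vartheta(x)$ is the asymptotic volume ratio of $T_xX$, equality holds in the Bishop--Gromov inequality centred at $y$. Thus $y$ is also a vertex. If $y\ne o$, the ray from $y$ through $o$ provides an opposite direction, so in any case $y\in L_x$.

By Lusin's theorem, $\mu$-a.e. $x$ is a density point of such a set $K$. The support of the limit measure then consists of limits of points of $K$.
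\end{proof}

Let now $\mu=\theta\haus^k\res\Sigma$ be $k$-rectifiable. By \cite{Kir}, almost all of $\Sigma$ is covered by images of bi-Lipschitz maps $\psi:A\subset\R^k\to X$. These maps are metrically differentiable a.e., and the area formula holds. We may assume that $A$ is compact and $\vartheta\circ\psi$ is continuous.

At a.e. $x=\psi(z)$, the rescalings of $\psi$ along some sequence $\rho_l\to0$ converge to an isometric embedding into $T_xX$ of $\R^k$, normed by the metric differential. By the previous proof, its image $P_x$ lies in the Euclidean space $L_x$. Hence the embedding is linear and the norm is Euclidean. Moreover
\begin{equation}\label{eq:plane}
\rho_l^{-k}\mu\wto\theta(x)\haus^k\res P_x .
\end{equation}
For a Lipschitz function $f$, the differential of $f\circ\psi$ is represented by a vector $\nabla^\mu f(x)\in P_x$. The scalar products of these vectors do not depend on the choices made, up to null sets, and the usual calculus rules hold. We will use the following weak continuity, which is seen in the charts $\psi$: if equi-Lipschitz functions converge uniformly, their tangential gradients converge weakly$^*$ in $L^\infty(\mu)$.

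For fixed $q$ and $\mu$-a.e. $x$, the differential of $\dist_q$ is linear on $P_x$. Comparing its values at $v$ and $-v$, we get
\begin{equation}\label{eq:grad}
\langle\nabla^\mu\dist_q(x),v\rangle=-\langle\xi,v\rangle\qquad\text{for all }v\in P_x,
\end{equation}
where $\xi$ is the direction of any minimizing geodesic from $x$ to $q$.

\subsection{Distance coordinates}

\begin{lemma}\label{lem:net}
There are $s\in(0,1/4)$, $\sigma>0$ and $J\in\mathbb N$, depending only on $n$ and $v$, such that the following holds. If $\haus^n(B_1(x_0))\ge v$, there is a $\sigma$-separated set $Q\subset B_1(x_0)\setminus B_{4s}(x_0)$ with $J$ elements. Moreover, if $J$ vectors $\zeta_q$ in a cone of dimension at most $n$ have norm at most $2$ and are $\sigma/4$-separated, then
\begin{equation}\label{eq:net}
\max_q|\langle\zeta_q,w\rangle|\ge\sigma|w|\qquad\text{for every $w$ in the cone.}
\end{equation}
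\end{lemma}

\begin{proof}
Choose $s$ so that $\haus^n(B_{4s}(x_0))\le v/2$. The annulus then contains a $\sigma$-separated set with at least $c(n,v)\sigma^{-n}$ points.

Given a unit vector $w$, there is a non-contracting map from the cone to $\R^n$ that preserves norms and turns $\langle\cdot,w\rangle$ into the first coordinate. It is obtained by iterating logarithm maps in the spaces of directions, starting at $w$. If \eqref{eq:net} fails, the images of the $\zeta_q$ lie in $\{|y|\le2,\ |y_1|\le\sigma\}$, so there are at most $C(n)\sigma^{1-n}$ of them. It suffices to take $\sigma$ small and $J$ between these two bounds.
\end{proof}

For $x\in B_{2s}(x_0)$, hinge comparison shows that the vectors $\zeta_q=\dist_q(x)\xi^q$ satisfy the hypothesis, for any choice of directions $\xi^q$ to the points $q\in Q$. Thus the map $b:=(\dist_q)_{q\in Q}$ satisfies
\begin{equation}\label{eq:immersion}
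|\mathrm d_xb(w)|\ge\tfrac\sigma2|w|\qquad\text{for all }x\in B_{2s}(x_0),\ w\in T_xX .
\end{equation}
If $X_i\to X$, the same holds for large $i$ with any points $q_i\to q$ in place of $q$.

\subsection{Matrix-valued measures}

We will use two results about a compactly supported measure $A$ on $\R^d$, with values in the non-negative symmetric matrices, whose divergence is a finite measure.

\begin{theorem}[Serre \cite{Serre}]\label{thm:serre}
If $A\ge N\,\mathrm{Id}\,\mathscr L^d$ for a function $N\ge0$, then $\|N\|_{L^{d/(d-1)}}\le C(d)\,|\dive A|(\R^d)$.
\end{theorem}

For $d\ge2$ this follows by applying the inequality $\int(\det A)^{1/(d-1)}\le C\|\dive A\|_{L^1}^{d/(d-1)}$ of \cite{Serre} to mollifications of $A$. For $d=1$ the exponent is $\infty$ and the statement is elementary.

\begin{theorem}[{\cite[Section 3]{ADHR}}]\label{thm:adhr}
If $\mathrm dA/\mathrm d|A|$ has rank at least $k$ at $|A|$-a.e. point, then $|A|\ll\haus^k$, and the restriction of $|A|$ to the set where its upper $k$-density is positive is $k$-rectifiable.
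\end{theorem}

\section{The distance function along a varifold}

For a rectifiable measure $\mu$ and a locally Lipschitz function $f$, set
\[
\Delta_\mu f(\varphi):=-\int\langle\nabla^\mu f,\nabla^\mu\varphi\rangle\di\mu .
\]
If $\Delta_\mu f\le C\mu$ with $C\ge0$, then $\Delta_\mu f$ is a Radon measure and $|\Delta_\mu f|\le2C\mu-\Delta_\mu f$. Hence, for $\varphi\ge0$,
\begin{equation}\label{eq:tv}
\int\varphi\di|\Delta_\mu f|\le\int\big(2C\varphi+|\nabla^\mu f|\,|\nabla^\mu\varphi|\big)\di\mu .
\end{equation}
If the $\Delta_\mu u^a$ are measures and $F$ is smooth, testing them with $\varphi\,\partial_aF(u)$ gives
\begin{equation}\label{eq:chain}
\Delta_\mu F(u)=\sum_a\partial_aF(u)\,\Delta_\mu u^a+\sum_{a,c}\partial_{ac}F(u)\,G^{ac}\mu,\qquad G^{ac}:=\langle\nabla^\mu u^a,\nabla^\mu u^c\rangle .
\end{equation}
We call $G$ the Gram matrix of $u$. For a compactly supported Lipschitz $\varphi$ and a smooth $\eta$ we also have
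\begin{equation}\label{eq:div}
\sum_c\int\varphi\,G^{ac}\,\partial_c\eta(u)\di\mu=-\int\varphi\,\eta(u)\di\Delta_\mu u^a-\int\eta(u)\langle\nabla^\mu u^a,\nabla^\mu\varphi\rangle\di\mu ,
\end{equation}
which bounds the divergence of $u_\#(\varphi G\mu)$. Finally, $\md^{-1}$ is increasing and concave, so \eqref{eq:def} and \eqref{eq:chain} imply that, away from $q$,
\begin{equation}\label{eq:lapd}
\Delta_\mu\dist_q\le\big(k\sqrt\kappa+k/\dist_q+\Lambda\big)\mu .
\end{equation}

\subsection{Examples}

\begin{proposition}\label{prop:examples}
\leavevmode
\begin{enumerate}
\item Let $X$ be a complete Riemannian manifold, and let $\mu$ be the weight of a rectifiable $k$-varifold in $U$ with mean curvature vector $|H|\le\Lambda$. Then $\mu\in\V(U;\kappa,\Lambda)$. For a.e. $q$, the function $f_q$ is smooth near $\mu$-a.e. point and
\begin{equation}\label{eq:vectorH}
\Delta_\mu f_q\le\big(k\,\md''(\dist_q)+\langle H,\nabla f_q\rangle\big)\mu .
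\end{equation}
\item Let $T$ be an integral $k$-current in an Alexandrov space $X$, in the sense of \cite{AK}, of least mass among those with the same boundary. Then $\|T\|\in\IV(X\setminus\spt\partial T;\kappa,0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Recall that $f_q''\le\md''(\dist_q)$ along unit speed geodesics.

(1) The cut locus relation is symmetric and cut loci have zero volume. By Fubini's theorem, the cut locus of a.e. $q$ is $\mu$-null. For such $q$, Riemannian convolution \cite{GW} gives smooth, locally equi-Lipschitz approximations $f^j$ of $f_q$. They satisfy $\nabla^2f^j\le\md''(\dist_q)+o(1)$ on compact sets, and $\nabla f^j\to\nabla f_q$ off the cut locus. Testing the first variation with $\varphi\nabla f^j$ gives \eqref{eq:vectorH}. By weak continuity of gradients, \eqref{eq:def} extends to every $q$.

(2) The tangent norms of rectifiable subsets of $X$ are Euclidean. Hence the mass of an integral current is its $\haus^k$-measure counted with multiplicity \cite[Section 9]{AK}. Let $\mu=\|T\|$ and $f=f_q$. Let $\varphi\ge0$ be supported in a small ball disjoint from $\spt\partial T$, and suppose that $f''\le\lambda$ on a larger concentric ball. Let $\Phi_t(x)$ be the point reached from $x$ after time $t\varphi(x)$ along the gradient flow of $f$.

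By \cite[Lemma 2.1.4]{Pet}, gradient curves $\alpha,\beta$ starting at $x,y$ satisfy, for $a\ge a'\ge0$ and $\tau:=\int_0^{a-a'}e^{\lambda t}\di t$,
\[
\dist(\alpha(a),\beta(a'))^2\le e^{2\lambda a'}\Big(\dist(x,y)^2+\big(2f(x)-2f(y)+\lambda\dist(x,y)^2\big)\tau+|\nabla f|^2(x)\,\tau^2\Big).
\]
Thus $\Phi_t$ is Lipschitz for small $t$. The square of its metric differential at $v\in P_x$ is at most
\[
(1+2\lambda t\varphi)|v|^2+2t\langle\nabla^\mu f,v\rangle\langle\nabla^\mu\varphi,v\rangle+Ct^2|v|^2 .
\]
Its Jacobian is therefore at most $1+t(k\lambda\varphi+\langle\nabla^\mu f,\nabla^\mu\varphi\rangle)+Ct^2$. Comparing $T$ with $(\Phi_t)_\#T$ gives $\Delta_\mu f\le k\lambda\mu$ on the small ball. Shrinking the balls, we obtain \eqref{eq:def}.
\end{proof}

\subsection{The Michael--Simon inequality}

\begin{proposition}\label{prop:MS}
Let $\haus^n(B_1(x_0))\ge v$ and $\mu\in\IV(U;\kappa,\Lambda)$. For every Lipschitz $\varphi\ge0$ with compact support in $U\cap B_{2s}(x_0)$,
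\[
\|\varphi\|_{L^{k/(k-1)}(\mu)}\le C(n,v,\Lambda)\int\big(|\nabla^\mu\varphi|+\varphi\big)\di\mu .
\]
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the integral on the right. Let $u$ consist of $k$ components of $b$, with Gram matrix $G$, and set $A:=u_\#(\varphi G\mu)$. By \eqref{eq:lapd}, \eqref{eq:tv} and \eqref{eq:div}, we have $|\dive A|(\R^k)\le C\mathcal E$.

By \eqref{eq:immersion} and the Cauchy--Binet formula, the finitely many sets $\Sigma_u:=\Sigma\cap\{\det G\ge c\}$ cover $\mu$-almost all of $\spt\varphi$, for some $c=c(n,v)>0$. On $\Sigma_u$, the eigenvalues of $G$ are bounded above and away from zero. The area formula gives $A\ge c'N\,\mathrm{Id}\,\mathscr L^k$, where
\[
N(z):=\sum_{x\in\Sigma_u\cap u^{-1}(z)}\theta(x)\varphi(x).
\]
By Theorem \ref{thm:serre}, $\|N\|_{k'}\le C\mathcal E$ with $k':=k/(k-1)$. If $k\ge2$, then $N^{k'}\ge\sum\theta\varphi^{k'}$ because $\theta\ge1$. If $k=1$, then $\varphi\le N\circ u$ on $\Sigma_u$. In both cases the area formula yields $\|\varphi\|_{L^{k'}(\mu\res\Sigma_u)}\le C\mathcal E$.
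\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}(3)]
The positive function $m(r):=\mu(B_r(p))$ satisfies $m^{(k-1)/k}\le C(m'+m)$ for a.e. $r<\min\{s,R\}$. As long as $m\le(2C)^{-k}$, this gives $(m^{1/k})'\ge1/(2Ck)$. The claim follows, since $m$ is non-decreasing.
\end{proof}

\subsection{Converging sequences}\label{ss:setting}

In this subsection $(X_i,p_i)\to(X,p)$ are $n$-dimensional, with curvature $\ge-\kappa_i$ and $\haus^n(B_1(p_i))\ge v$. We are given
\[
\mu_i\in\V(B_R(p_i);\kappa_i,\Lambda_i),\qquad\kappa_i\to\kappa,\qquad\Lambda_i\to\Lambda,
\]
and $\mu_i$ converges weakly to a Radon measure $\mu$ on $B_R(p)$. Multiplicities are real, and $\mu$ need not be rectifiable. We write $\nabla^i$ and $\Delta_i$ for $\nabla^{\mu_i}$ and $\Delta_{\mu_i}$. Dividing distances by $\rho$ replaces $(\kappa_i,\Lambda_i)$ with $(\rho^2\kappa_i,\rho\Lambda_i)$.

We call a sequence of functions $h_i$ \emph{tame} over an open subset of $B_R(p)$ if, locally on that set, the $h_i$ are equi-Lipschitz, converge uniformly, and have $|\Delta_ih_i|$ uniformly bounded in mass. If $q_i\to q$, then by \eqref{eq:tv} the sequence $f_{q_i}$ is tame, and so is $\dist_{q_i}$ away from $q$. By \eqref{eq:chain}, smooth functions of finitely many tame sequences are tame.

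\begin{lemma}\label{lem:local}
If $h_i$ is tame and its limit vanishes $\mu$-a.e., then $|\nabla^ih_i|^2\mu_i\wto0$ and $\Delta_ih_i\wto0$.
\end{lemma}

\begin{proof}
Let $\chi$ be a Lipschitz cut-off. Testing $\Delta_ih_i$ with $\chi\max\{-\eps,\min\{h_i,\eps\}\}$ gives
\[
\int_{\{|h_i|<\eps\}}\chi\,|\nabla^ih_i|^2\di\mu_i\le C\eps,
\]
with $C$ independent of $i$ and $\eps$. On the other hand, $\mu_i(\{|h_i|\ge\eps\}\cap\spt\chi)\to0$ and the gradients are bounded. This proves the first claim, which implies the second.
\end{proof}

\begin{proposition}\label{prop:split}
Assume that $\kappa=\Lambda=0$, that $X=\R^j\times Y$ with $p=(0,y_0)$, and that $\mu$ is concentrated on $L:=\R^j\times\{y_0\}$. If $j<k$, then $\mu=0$. Otherwise there are tame maps $u_i$, converging to the projection onto $\R^j$, such that:
\begin{enumerate}
\item $|\Delta_iu_i^a|\wto0$ for each $a$;
\item the distance from the Gram matrix $G_i$ of $u_i$ to the set of orthogonal projections of rank $k$ tends to zero locally in $\mu_i$-measure;
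\item $\mu$ is the weight of a classical stationary $k$-varifold in $L\cap B_R(p)$.
\end{enumerate}
In all cases $\Delta_if_{p_i}\wto k\mu$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $x^a$ be the coordinates on $\R^j$. Choose $t_i\to\infty$ slowly, and points $z_i^{\pm a}\in X_i$ approximating $(\pm t_ie_a,y_0)$, so that
\[
u_i^a:=\dist_{z_i^{-a}}-t_i\to x^a,\qquad \bar u_i^a:=\dist_{z_i^{a}}-t_i\to-x^a
\]
locally uniformly. By \eqref{eq:lapd}, both Laplacians are at most $\eps_i\mu_i$ on bounded sets, with $\eps_i\to0$. Lemma \ref{lem:local} gives
\[
|\Delta_iu_i^a|+|\Delta_i\bar u_i^a|\le4\eps_i\mu_i-\Delta_i(u_i^a+\bar u_i^a)\wto0,
\]
which is (1).

\textbf{Step 2.} Fix $x_0\in L\cap B_R(p)$. Take $Q$ from Lemma \ref{lem:net}, and points $q_i\to q$ for $q\in Q$. The restriction $F_q$ of $\dist_q$ to $L$ is smooth near $x_0$. The sequence
\[
h_i^q:=\dist_{q_i}-F_q(u_i)
\]
is tame near $x_0$, and its limit vanishes on $L$. By Lemma \ref{lem:local}, outside sets of vanishing $\mu_i$-measure, the gradients $\nabla^ih_i^q$ and the distance from $L$ tend to zero uniformly near $x_0$.

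It therefore suffices to prove the following claim. Let $x_i\to x\in L\cap B_s(x_0)$ be points where \eqref{eq:grad} holds for all the functions involved, and where $|\nabla^ih_i^q|(x_i)\to0$ for all $q\in Q$. Then $|\mathrm du_i(v_i)|\to1$ for any unit vectors $v_i\in P_{x_i}$. This implies (2), and forces $\mu=0$ when $j<k$.

Pass to a subsequence along which the cones $T_{x_i}X_i$ converge to a cone $\mathcal C$ of dimension at most $n$. We may assume that $v_i\to v$, and that the directions of chosen geodesics to $z_i^{\pm a}$ and $q_i$ converge to $\xi^{\pm a}$ and $\xi^q$. The vector $v$ has an opposite, so it lies in the spine of $\mathcal C$. The geodesics towards $z_i^{\pm a}$ converge to $t\mapsto x\pm te_a$.

Let $g$ be either $\dist_q$ or $x^c$, and let $\xi^g$ be $\xi^q$ or $\xi^{-c}$ respectively. Apply \eqref{eq:hinge} along the geodesics towards $z_i^{\pm a}$, then let $i\to\infty$ and $t\to0$. This gives
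\begin{equation}\label{eq:angles}
\langle\xi^g,\xi^{\pm a}\rangle\le\mp\partial_ag(x).
\end{equation}
For $g=x^a$, we find that $\xi^a$ and $\xi^{-a}$ are opposite. They lie in the spine, and so both inequalities in \eqref{eq:angles} are equalities, for every $g$. In particular $\xi^1,\dots,\xi^j$ are orthonormal and $\langle\xi^q,\xi^a\rangle=-\partial_aF_q(x)$.

By \eqref{eq:grad}, $\mathrm du_i^a(v_i)\to\alpha_a:=\langle\xi^a,v\rangle$. The condition $\mathrm dh_i^q(v_i)\to0$ now reads
\[
\Big\langle\xi^q,\ v-\sum_a\alpha_a\xi^a\Big\rangle=0\qquad\text{for all }q\in Q .
\]
The vectors $\dist_q(x)\xi^q$ satisfy the hypothesis of \eqref{eq:net} in $\mathcal C$. Hence $v=\sum_a\alpha_a\xi^a$ and $|\alpha|=1$, as claimed.

\textbf{Step 3.} By (2), the images of $\mu_i$ under $x\mapsto(x,G_i(x))$ subconverge to a $k$-varifold in $L$ with weight $\mu$. Let $\eta$ be smooth with compact support in $L\cap B_R(p)$. Apply \eqref{eq:div} with a cut-off $\varphi$ equal to $1$ on a neighbourhood of $\spt\eta$. The right-hand side tends to zero, so the varifold is stationary.

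Finally, $f_{p_i}-|u_i|^2/2$ is tame, with limit vanishing on $L$. By \eqref{eq:chain},
\[
\Delta_i(|u_i|^2/2)=\sum_au_i^a\Delta_iu_i^a+(\operatorname{tr}G_i)\,\mu_i\wto k\mu .
\]
The last assertion follows from Lemma \ref{lem:local}.
\end{proof}

The next statement is the first variation formula for the dilations of a cone.

\begin{proposition}\label{prop:cone}
Assume that $\kappa=0$ and that $X$ is a cone with vertex $p$.
\begin{enumerate}
\item If $\Lambda=0$, then $\Delta_if_{p_i}\wto k\mu$.
\item Suppose that the $X_i$ are Riemannian manifolds and that the $\mu_i$ have mean curvature vectors $|H_i|\le\Lambda_i$. Choose the points $p_i$ so that \eqref{eq:vectorH} holds for them. Then
\[
\Delta_if_{p_i}-\langle H_i,\nabla f_{p_i}\rangle\mu_i\wto k\mu .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The statement is local, so we may assume $R<\infty$. Set $D_ig:=0$ in case (1), and $D_ig:=\langle H_i,\nabla g\rangle$ in case (2). In case (2), all base points of distance functions are chosen so that \eqref{eq:vectorH} holds. For $x\in B_R(p)$, $x_i\to x$, and a suitable sequence $\eps_i\to0$, the measures
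\[
\nu_i^x:=\big(k+\eps_i+D_if_{x_i}\big)\mu_i-\Delta_if_{x_i}
\]
are non-negative and locally uniformly bounded. Along a subsequence $\nu_i^p\wto\nu$. We must show that $\nu=0$.

\textbf{Step 1.} We compare $\nu$ with $\nu_i^x$. Let $x\ne p$ and $\ell:=\dist(p,x)$. Let $\beta(y):=-\dist_p(y)\cos\angle_p(x,y)$ be the Busemann function of the ray from $p$ through $x$. The cosine law in $X$ is
\[
f_x=f_p+\ell\beta+\ell^2/2 .
\]
Approximate $\beta$ by $\beta_i:=\dist_{z_i}-\dist_{z_i}(p_i)$, with $z_i$ diverging slowly along that ray. As in \eqref{eq:lapd}, we have $\Delta_i\beta_i\le(D_i\beta_i+o(1))\mu_i$. The sequence $h_i:=f_{p_i}+\ell\beta_i+\ell^2/2-f_{x_i}$ is tame with limit zero, so $\Delta_ih_i\wto0$. Moreover
\[
\nu_i^p-\nu_i^x\le(D_ih_i+o(1))\mu_i-\Delta_ih_i .
\]
In case (2), apply \eqref{eq:hinge} to $\dist_{z_i}$ along the geodesic from a point $y$ near $x$ to $p_i$. It gives
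\[
\langle\nabla\dist_{p_i},\nabla\beta_i\rangle(y)\le-\cos\angle_p(x,y)+o(1).
\]
Hence $|\nabla h_i|\le C\rho+o(1)$ on $B_{2\rho}(x_i)$ for $\rho<\ell/4$.

Fix a smooth non-increasing function $\eta$, equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$. Set
\[
e(x,\rho):=\limsup_{i\to\infty}\int\eta(\dist_{x_i}/\rho)\di\nu_i^x .
\]
In both cases we have shown that, for small $\rho$,
\begin{equation}\label{eq:compare}
\nu(B_\rho(x))\le e(x,\rho)+C\rho\,\mu(B_{2\rho}(x)).
\end{equation}
For $x=p$ this is trivial.

\textbf{Step 2.} We estimate $e(x,\rho)$. Since $\eta'\le0$, we have $\Delta_if_{x_i}(\eta(\dist_{x_i}/\rho))\ge0$. Thus
\begin{equation}\label{eq:O}
e(x,\rho)\le C\mu(B_{2\rho}(x))\qquad\text{for every $x$ and small $\rho$.}
\end{equation}
We claim that
\begin{equation}\label{eq:o}
e(x,\rho)=o\big(\mu(B_{2\rho}(x))\big)\quad\text{as }\rho\to0,\qquad\text{for $\mu$-a.e. }x.
\end{equation}
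Let $x\in\spt\mu$ be as in Lemma \ref{lem:spine}. Suppose that $e(x,\rho_l)>c\,m_l$, where $\rho_l\to0$, $c>0$ and $m_l:=\mu(B_{2\rho_l}(x))$. After passing to a subsequence, we can choose $i_l$ so large that:
\begin{itemize}
\item $(X_{i_l},\dist/\rho_l,x_{i_l})\to T_xX$;
\item $\mu_{i_l}/m_l$ converges on $B_2(o)$ to a measure concentrated on $L_x$;
\item $\int\eta(\dist_{x_{i_l}}/\rho_l)\di\nu^x_{i_l}>c\,m_l$.
\end{itemize}
The rescaled sequence satisfies the hypotheses of Proposition \ref{prop:split}. The Laplacian of $f_{x_{i_l}}$ is unchanged when this function is rescaled with the space, and $|D_{i_l}f_{x_{i_l}}|\le C\rho_l$ on the ball considered. The last assertion of that proposition gives $\nu^x_{i_l}/m_l\wto0$, a contradiction.

\textbf{Step 3.} For $\nu$-a.e. $x$, the ratio $\mu(B_\rho(x))/\nu(B_\rho(x))$ has a finite limit and \eqref{eq:doubling} holds. By \eqref{eq:compare} and \eqref{eq:O}, this limit is positive, so $\nu\ll\mu$. Then \eqref{eq:compare} and \eqref{eq:o} give $\nu(B_\rho(x))=o(\nu(B_{2\rho}(x)))$ for $\nu$-a.e. $x$. By \eqref{eq:doubling}, $\nu=0$.
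\end{proof}

\section{Compactness, monotonicity and consequences}

\subsection{The compactness theorem}

We prove Theorem \ref{thm:compact} in a slightly more general form.

\begin{theorem}\label{thm:compact2}
In the setting of Section \ref{ss:setting}, suppose that the $\mu_i$ have integer multiplicity. Then $\mu\in\IV(B_R(p);\kappa,\Lambda)$, and the supports converge locally in the Hausdorff sense.
\end{theorem}

\begin{proof}
The lower bound in Theorem \ref{thm:mono}(3) is locally uniform in $i$. It gives the convergence of the supports, and shows that $\mu$ has positive lower $k$-density on its support.

\textbf{Step 1.} We prove that $\mu$ is rectifiable. Fix $x_0\in B_R(p)$ and the maps $b_i\to b$ of \eqref{eq:immersion}, with values in $\R^J$. Let $\chi\ge0$ be a Lipschitz cut-off supported near $x_0$. On its support, the Gram matrices $G_i$ of $b_i$ lie in
\[
\mathcal K:=\big\{G\ge0:\ \operatorname{tr}G\le J,\ \ \lambda_k(G)+\dots+\lambda_J(G)\ge\sigma^2/4\big\},
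\]
where $\lambda_1\ge\dots\ge\lambda_J$ are the eigenvalues. This set is compact and convex, because the sum of the smallest eigenvalues is concave. Its elements have rank at least $k$.

A subsequence of $(b_i)_\#(\chi G_i\mu_i)$ therefore converges to $G\,b_\#(\chi\mu)$, with $G\in\mathcal K$ almost everywhere. By \eqref{eq:div}, the divergence of the limit is a finite measure. Since $b$ is Lipschitz, $b_\#(\chi\mu)$ has positive lower $k$-density at almost every point. By Theorem \ref{thm:adhr}, it is $k$-rectifiable.

By \eqref{eq:immersion}, $\liminf_{y\to x}|b(y)-b(x)|/\dist(x,y)\ge\sigma/2$ at every $x$ near $x_0$. So a neighbourhood of $x_0$ is a countable union of Borel sets on which $b$ is bi-Lipschitz. The image under $b$ of the restriction of $\chi\mu$ to any of these sets is dominated by $b_\#(\chi\mu)$, and is thus rectifiable. Hence $\mu=\theta\haus^k\res\Sigma$ is $k$-rectifiable.

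\textbf{Step 2.} We prove that $\theta$ is an integer. Let $x$ satisfy \eqref{eq:plane}. Choose $i_l$ so large that the spaces $X_{i_l}$, rescaled by $1/\rho_l$, converge to $T_xX$, and that
\[
\tilde\mu_l:=\rho_l^{-k}\mu_{i_l}\wto\theta(x)\haus^k\res P_x .
\]
In the rescaled metrics, the measures $\tilde\mu_l$ have integer multiplicities $\theta_l$. Proposition \ref{prop:split}, with $L=P_x\cong\R^k$, provides maps $u_l$ whose Gram matrices $G_l$ tend to the identity locally in measure.

Let $\chi$ be a cut-off equal to $1$ on $B_1$ and supported in $B_2$. By the area formula,
\[
(u_l)_\#\big(\chi\sqrt{\det G_l}\,\tilde\mu_l\big)=N_l\,\mathscr L^k,\qquad N_l(z):=\sum_{y\in u_l^{-1}(z)}\chi(y)\theta_l(y).
\]
Thus $N_l\to\theta(x)\chi$ as distributions on $\R^k$. By \eqref{eq:div},
\[
DN_l=\dive A_l+g_l,\qquad A_l:=(u_l)_\#\big(\chi(\sqrt{\det G_l}\,\mathrm{Id}-G_l)\tilde\mu_l\big),
\]
where $|A_l|(\R^k)\to0$, the measures $g_l$ have bounded mass, and all supports lie in a fixed ball. If $\Gamma$ is the fundamental solution of the Laplacian, then
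\[
N_l=\nabla^2\Gamma*A_l+\nabla\Gamma*g_l .
\]
The second term is precompact in $L^1_{\rm loc}$. The first is a locally integrable function and tends to zero as a distribution. It also tends to zero in measure, by the weak $(1,1)$ Calder\'on--Zygmund estimate applied to mollifications of $A_l$. Consequently $N_l\to\theta(x)\chi$ in measure.

The points of $B_1$ contribute an integer to $N_l(z)$. The contribution of the remaining points tends to zero in $L^1(\{|z|<1/2\})$. Hence $\theta(x)$ is an integer.

\textbf{Step 3.} We prove \eqref{eq:def}. First we claim that, if $q_i\to q$ and $q_i'\to q'$, then
\begin{equation}\label{eq:gamma}
\langle\nabla^if_{q_i},\nabla^if_{q_i'}\rangle\mu_i\wto\langle\nabla^\mu f_q,\nabla^\mu f_{q'}\rangle\mu .
\end{equation}
Any subsequential limit of the left-hand side has the form $\gamma\mu$ with $\gamma$ locally bounded. Blow up as in Step 2, at a Lebesgue point $x$ of $\gamma$ where $f_q$ and $f_{q'}$ are tangentially differentiable. If $i_l$ is large enough, the rescaled left-hand side converges to $\gamma(x)\theta(x)\haus^k\res P_x$. Also, $(f_{q_{i_l}}-f_q(x))/\rho_l$ converges to the differential of $f_q$ at $x$, and it is tame by \eqref{eq:tv}.

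Subtracting $\langle\nabla^\mu f_q(x),u_l\rangle$ from the latter gives a tame sequence whose limit vanishes on $P_x$. The same holds for $q'$. Lemma \ref{lem:local} and $G_l\to\mathrm{Id}$ now give $\gamma(x)=\langle\nabla^\mu f_q,\nabla^\mu f_{q'}\rangle(x)$, which proves \eqref{eq:gamma}.

By \eqref{eq:gamma}, inequality \eqref{eq:def} passes to the limit for test functions $\eta(f_p)F(f_{q_1},\dots,f_{q_m})$. Here $\eta,F\ge0$ are smooth and $\eta(f_p)$ has compact support in $B_R(p)$. Every admissible $\varphi$ is a uniform, equi-Lipschitz limit of such functions. To see this, start from $\min_j\{\varphi(q_j)+\Lip(\varphi)\,\md^{-1}(f_{q_j}+\eps)\}$ over a fine net, mollify the minimum, and multiply by a cut-off equal to $1$ on $\spt\varphi$. Weak continuity of gradients concludes the proof.
\end{proof}

\subsection{The monotonicity formula}

\begin{proof}[Proof of Theorem \ref{thm:mono}(1) and (2)]
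Consider first any sequence as in Proposition \ref{prop:cone}(1). Test with $\eta(\dist_{p_i}/t)$, where $t<R$ and $\eta$ is smooth, non-increasing and zero on $[1,\infty)$. Since $|\nabla^i\dist_{p_i}|\le1$, we get
\[
k\int\eta(\dist_p/t)\di\mu\le-\int\frac{\dist_p}{t}\,\eta'(\dist_p/t)\di\mu .
\]
This says that $t^{-k}\int\eta(\dist_p/t)\di\mu$ is non-decreasing. Hence
\begin{equation}\label{eq:mono}
t\mapsto t^{-k}\mu(B_t(p))\quad\text{is non-decreasing on }(0,R).
\end{equation}
A constant sequence gives (1).

For (2), let $\mathcal V(r)$ be the ratio between $\haus^n(B_r(p))$ and the volume of a hyperbolic ball of radius $r$. It is non-increasing, and $c(n,v)\le\mathcal V\le1$ on $(0,1]$. Call a radius $r\le R$ \emph{good} if $r\le\delta^2$ and $\mathcal V(\delta r)-\mathcal V(r/\delta)\le\delta$. We claim that, if $\delta=\delta(n,v,\Lambda,\eps)$ is small, then
\[
\mu(B_{r/2}(p))\le2^{\eps-k}\mu(B_r(p))\qquad\text{for every good }r .
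\]
Otherwise take counterexamples with $\delta\to0$. Rescale so that $r=1$, and normalize the mass of the unit ball to be $1$. The limit space is a volume cone, hence a cone. The limit measure has $\mu(B_1)\le1$ and $\mu(\overline B_{1/2})\ge2^{\eps-k}$, contradicting \eqref{eq:mono}.

By monotonicity of $\mathcal V$, at most $C(\delta)$ of the radii $2^{-j}R$ are not good. Iterating the claim proves (2).
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Consider a stationary integral $k$-varifold in $B_1\subset\R^n$ whose support contains $0$ and whose mass is at most $(1+\eta)\omega_k$. By Allard's theorems \cite{Allard}, we can choose $\eta=\eta(n,\eps)$ and then $\tau\in(0,1/4)$ so that:
\begin{itemize}
\item[(a)] the mass of $\overline B_\tau$ is at most $(1+\eta/2)\omega_k\tau^k$;
\item[(b)] for $t\le1/2$, the masses of $B_t$ and $\overline B_t$ differ from $\omega_kt^k$ by at most $\eps t^k/2$, and in $B_{3t/2}$ the support is within Hausdorff distance $\eps t/10$ of a $k$-plane through $0$.
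\end{itemize}
If the mass is at most $\omega_k$, the varifold is a flat disc of multiplicity one.

Now take a sequence of data as in the theorem, with $\delta_i\to0$. Rescale around points $x_i\in\spt\mu_i$ by radii $r_i$ such that $B_{r_i}(x_i)\subset B_1(p_i)$, $r_i\le1$ and $\mu_i(B_{r_i}(x_i))\le(1+\eta)\omega_kr_i^k$. By the Bishop--Gromov inequality, the rescaled spaces converge to $\R^n$. By Theorem \ref{thm:compact2}, the measures subconverge, together with their supports, to an integer rectifiable measure. By Proposition \ref{prop:split} it is the weight of a stationary varifold, which is then integral by Allard's rectifiability theorem.

Call a pair $(x,r)$, with $x\in\spt\mu\cap B_{1/2}(p)$ and $r\le1/4$, \emph{admissible} if $\mu(B_r(x))\le(1+\eta)\omega_kr^k$. The compactness just described shows that, for $\delta$ small enough:
\begin{itemize}
\item every pair $(x,1/4)$ is admissible, because the limit at unit scale is a flat disc;
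\item if $(x,r)$ is admissible, so is $(x,\tau r)$, by (a);
\item if $(x,r)$ is admissible, the conclusions of the theorem hold at $x$ for all radii in $[\tau r/2,r/2]$, by (b).
\end{itemize}
Iterating covers all radii up to $1/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:soap}]
Let $A_i$ be the area of $\partial E_i$, let $\mathbf n$ be its outer normal, and let $V_i:=\vol(E_i)$. The volumes $V_i$ are bounded, and $A_i\ge c>0$ by Theorem \ref{thm:mono}(3). Moving $p_i$ slightly, we may assume that \eqref{eq:vectorH} holds for $q=p_i$.

\textbf{Step 1.} Apply Proposition \ref{prop:cone}(2) to the probability measures $\mu_i:=A_i^{-1}\haus^{n-1}\res\partial E_i$, with a test function equal to $1$ on their supports. The mean curvature vector is $-(n-1+o(1))\mathbf n$, so
\[
\int\langle\mathbf n,\nabla f_{p_i}\rangle\di\mu_i\to1 .
\]
The divergence theorem, applied to the smooth approximations of $f_{p_i}$ from Proposition \ref{prop:examples}, bounds $\int_{\partial E_i}\langle\mathbf n,\nabla f_{p_i}\rangle$ from above by $(n+o(1))V_i$. Hence the areas $A_i$ are bounded and
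\begin{equation}\label{eq:mink}
A_i\le nV_i+o(1).
\end{equation}

\textbf{Step 2.} Let $g_i:=\dist(\cdot,M_i\setminus E_i)$, and let $\tau_i$ be the cut time of the inward normal geodesics from $\partial E_i$. By the Heintze--Karcher comparison \cite{HK}, $\tau_i\le1+o(1)$. Moreover, before the cut time, the normal Jacobian at time $t$ is at most $(1-t)_+^{n-1}+o(1)$. Therefore
\[
nV_i\le A_i-\int_{\partial E_i}(1-\tau_i)_+^n+o(1),\qquad n\vol(\{g_i>t\})\le A_i(1-t)^n+o(1)
\]
for $0\le t\le1$. By \eqref{eq:mink}, along a subsequence $V_i\to V>0$ and $A_i\to nV$. In addition, there are $\eps_i\to0$ such that $\tau_i\ge1-\eps_i$ outside a subset of $\partial E_i$ of vanishing area. Call a normal segment \emph{long} if $\tau_i\ge1-\eps_i$. The long segments cover $E_i$ up to a set of vanishing volume.

\textbf{Step 3.} We may assume that $g_i\to g$ uniformly. Then $0\le g\le1$. Since $\vol(\{0<g_i\le t\})\le Ct$, the sets $E_i$ converge in $L^1$ to $E:=\{g>0\}$, and $\haus^n(E)=V$.

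Let $S:=\{g=1\}$. Every $w\in E$ is a limit of points on long segments. Following these segments to their ends gives $\dist(w,S)\le1-g(w)$. As $g$ is $1$-Lipschitz, we conclude that
\[
g=(1-\dist(\cdot,S))_+,\qquad E=\bigcup_{y\in S}B_1(y).
\]
By Step 2, the $r$-neighbourhood of $S$ has measure at most $Vr^n$ for $r\le1$. Letting $r\to0$, we get $\omega_n\sum_{y\in S'}\vartheta(y)\le V$ for every finite $S'\subset S$. Since $\vartheta\ge\vartheta(p)>0$ on $X$, the set $S$ is finite. The Bishop--Gromov inequality now yields
\[
V=\haus^n(E)\le\sum_{y\in S}\haus^n(B_1(y))\le\omega_n\sum_{y\in S}\vartheta(y)\le V .
\]
Equality holds throughout. So the balls are disjoint and conical, and $A_i\to n\omega_n\sum_{y\in S}\vartheta(y)$.

It remains to prove the Hausdorff convergence. By Theorem \ref{thm:mono}(3), every point of $\partial E_i$ is within distance $o(1)$ of the foot of a long segment. Hence all limit points of $\partial E_i$ are at distance $1$ from $S$. Conversely, a point at distance $1$ from $S$ is a limit of points $w\in E$ with $g(w)\to0$. Each such $w$ lies within $g(w)+o(1)$ of $\partial E_i$, which concludes the proof.
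\end{proof}

\end{document}
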